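\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ttt}{\mathbf{t}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}

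\begin{document}

\title{Finite-Time Fission in the Hydrodynamics\\ of a Moving Elastic Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The reduced elastic surface model describes a membrane as a viscous, incompressible two-dimensional fluid that has inertia and resists bending. The model is known to be locally well-posed. We prove that its smooth solutions can break down in finite time by a change of topology. For every positive viscosity there are embedded spheres, with arbitrarily small velocity and with energy arbitrarily close to that of two round spheres, that divide into two vesicles. The velocity and the mean curvature stay bounded, while a catenoidal neck closes at the rate $(T-t)/|\log(T-t)|^2$. This behavior is stable under perturbations that keep the axial and mirror symmetries. The main difficulty is an energy estimate for a quasilinear dispersive system, coupled to a nonlocal tension, on a collapsing surface.
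\end{abstract}

\section{Introduction}

A vesicle is a closed lipid bilayer. On scales much larger than its thickness, the bilayer behaves as a viscous and incompressible two-dimensional fluid that resists bending. In the absence of spontaneous curvature, its Helfrich energy \cite{Helfrich} equals
\[
\int_\Gamma H^2\,dA
\]
up to a factor and a topological constant, where $H$ is the mean curvature of the surface $\Gamma$. Many processes involving membranes, endocytosis among them, end with the closing of a narrow neck and the division of one vesicle into two. We ask whether the equations of membrane hydrodynamics can produce such an event in finite time.

Equations for fluid surfaces go back to Scriven \cite{Scriven} and Waxman \cite{Waxman}. Hu-Zhang-E \cite{HZE} derived models, with and without a surrounding fluid, that obey the natural energy law. For a surface $\Gamma_t$ with Lagrangian parametrization $\RR(\cdot,t)$, their reduced elastic surface model reads
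\begin{equation}\label{eq:model}
\left\{
\begin{array}{l}
\p_t\RR=\vv,\\[1mm]
\p_t\vv=\dv_\Gamma\big(-\Pi\, I_\Gamma+2\varepsilon_0S\big)-\frac12\big(\Delta_\Gamma H+2H(H^2-K)\big)\nn,\\[1mm]
\dv_\Gamma\vv=0.
\end{array}\right.
\end{equation}
Here $\nn$ is the unit normal, $K$ the Gaussian curvature, $I_\Gamma$ the tangential projection, $\Pi$ the surface pressure, $S$ the rate of strain, and $\varepsilon_0>0$ the viscosity. We denote the second fundamental form by $A$. Smooth solutions satisfy
\begin{equation}\label{eq:law}
\frac{d}{dt}\int_{\Gamma_t}\big(H^2+|\vv|^2\big)\,dA=-4\varepsilon_0\int_{\Gamma_t}|S|^2\,dA.
\end{equation}

The local theory of \eqref{eq:model} began with the cylindrical case, treated by Hu-Song-Zhang \cite{HSZ}. Wang-Zhang-Zhang \cite{WZZ} proved local existence and uniqueness for closed surfaces by means of isothermal coordinates, with full details for tori and an outline for other topologies. Recently Abels-Liu-Poiatti \cite{ALP} gave a different proof, for all topologies and at lower regularity. For related models with a surrounding fluid, see Cheng-Coutand-Shkoller \cite{CCS} for local existence and Lengeler \cite{Lengeler} for the stability of local minimizers without inertia.

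Much less is known about singularities. The statics of narrow catenoidal necks was analyzed in \cite{Fourcade}. Broussinos-Saintillan \cite{BS} study, without inertia, the narrowing of a neck under an osmotic force. Among fourth-order parabolic flows, Blatt \cite{Blatt} found Willmore flows that become singular in finite or infinite time, and Wheeler \cite{Wheeler} constructed a self-similar pinch-off for surface diffusion. As far as we know, it has remained open whether a smooth solution of \eqref{eq:model} can break down at all.

We show that it can, and that the breakdown is a fission. A \emph{symmetric state} is a smooth embedded sphere $\Gamma\subset\mathbb R^3$ with a smooth velocity $\vv$, $\dv_\Gamma\vv=0$, both invariant under all orthogonal maps that preserve the $z$-axis. These maps include the reflection $z\mapsto-z$. Let $r$ be the distance to the axis, and let $\la$ be the radius of the equator $\Gamma\cap\{z=0\}$.

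\begin{Theorem}\label{thm:main}
Let $\varepsilon_0>0$ and $\alpha>0$. There is a nonempty set of symmetric states $(\Gamma_0,\vv_0)$, open among symmetric states in the $C^\infty$ topology, with
\[
\|\vv_0\|_{L^\infty}<\alpha,\qquad \int_{\Gamma_0}\big(H^2+|\vv_0|^2\big)\,dA<8\pi+\alpha,
\]
for which the smooth solution of \eqref{eq:model} has a finite maximal time $T$ and the following properties.
\begin{enumerate}
\item[(1)] The surface $\Gamma_t$ is embedded for all $t<T$, and for some $c>0$ depending on the solution,
\[
\la(t)=\big(c+o(1)\big)\frac{T-t}{|\log(T-t)|^2}\qquad\text{as }t\to T.
\]
\item[(2)] The velocity and the mean curvature are bounded uniformly on $[0,T)$, whereas $\max_{\Gamma_t}|A|$ is comparable to $1/\la(t)$. The surfaces $\la(t)^{-1}\Gamma_t$ converge in $C^2_{\rm loc}$ to the catenoid $r=\cosh z$.
\item[(3)] The maps $\RR(\cdot,t)$ converge uniformly as $t\to T$. The image of the limit is the union of two embedded $C^{1,1}$ spheres that have only the origin in common.
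\end{enumerate}
\end{Theorem}

\begin{Remark}
Every closed surface satisfies Willmore's inequality $\int H^2dA\ge4\pi$. Two vesicles therefore carry energy at least $8\pi$, and in view of \eqref{eq:law} the number $8\pi$ cannot be lowered.
\end{Remark}

\begin{Remark}
Our initial states consist of two unit spheres, joined by a thin neck, that move slowly toward each other. We make no claim about perturbations that break the symmetry, or about the model with a surrounding fluid.
\end{Remark}

Let us describe the mechanism heuristically. System \eqref{eq:model} and its energy are invariant under parabolic scaling, so the problem is energy-critical. Viscosity is a weak obstacle to pinching, because a shrinking catenoid dissipates energy only at a rate of order $\dot\la^2$. As in \cite{WZZ}, the normal velocity $V$ and the mean curvature form a system of Schr\"odinger type. For $\la\ll r\ll\sqrt{T-t}$ this system is almost stationary, and matching with the catenoid gives $V\approx\dot\la\log(r/\la)$. At distances beyond $\sqrt{T-t}$, which is $\sqrt\la$ up to logarithms, the velocity has no time left to change. These two facts lead to
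\[
\tfrac12|\log\la|\,\ddot\la\approx\dot\la^2/\la,\qquad\text{that is,}\qquad \dot\la\approx-c\,|\log\la|^{-2}.
\]
So the neck slows down, but too little to stay open. The same rate was predicted for the harmonic map heat flow in \cite{BHK} and proved by Rapha\"el-Schweyer \cite{RS}. Merle-Rapha\"el-Rodnianski \cite{MRR} obtained it for Schr\"odinger maps, for a set of data of codimension one.

From \cite{RRod,MRR,RS} we borrow the general strategy: modulation equations are closed by a higher-order energy, corrected by terms that live on the concentrating core. Those problems are posed on a fixed flat domain. Ours is quasilinear, its domain collapses, and it contains a tension that solves an elliptic equation on that domain. We work with the squared $L^2$ norm $E$ of the \emph{material time derivatives} of $V$ and $H$. Since the area element is conserved, this choice keeps the principal part skew-adjoint and loses no derivatives. All but three terms in $dE/dt$ are then negligible by a power of $\la$. The remaining three are exactly of the size that would spoil the law for $\la$. We prove that their leading parts cancel against the dissipation, up to time derivatives of small functionals. This gains a factor $|\log\la|^{-1}$, which is enough.

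Section 2 recalls the local theory and the kinematics of a surface of revolution. In Section 3 we rewrite the model as a system for the normal velocity, the mean curvature and the tension. Section 4 treats the linearization at the catenoid and contains the cancellation. Section 5 gives the nonlinear estimates and the proof of Theorem \ref{thm:main}. A continuation criterion and some elliptic estimates are proved in the appendix.

\section{The elastic model for a membrane of revolution}

We use $t/2$ as the new time, which changes only constants in Theorem \ref{thm:main}, and we put
\[
h=2H,\qquad \sigma=-4\Pi,\qquad \mu=4\varepsilon_0,\qquad \Delta=\Delta_\Gamma,\qquad L=\Delta+|A|^2.
\]
A dot, or $D_t$, denotes the material derivative. The momentum equation becomes
\begin{equation}\label{eq:mom}
\dot\vv=\dv_\Gamma(\sigma I_\Gamma+\mu S)-\big(Lh-\tfrac12h^3\big)\nn.
\end{equation}

\subsection{Symmetric solutions}

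We use the following result \cite[Theorem 1.1]{WZZ}; see also \cite{ALP}. For every odd $j\ge5$, a closed initial surface of class $H^{j+2}$ and an incompressible initial velocity of class $H^j$ give rise to a unique local solution of \eqref{eq:model}, continuous in time with values in these spaces. By uniqueness, the solution inherits the symmetries of its data. In the appendix we deduce the following.

\begin{Proposition}\label{prop:cont}
A symmetric state generates a unique smooth solution on a maximal interval $[0,T)$. If $T<\infty$, then $|A|+|\vv|+|S|+|\sigma|$ is not bounded uniformly on $[0,T)$.
\end{Proposition}

\subsection{Geometric quantities and their evolution equations}

Half of the surface is generated by a curve $(r,z)$ running from the equator to a pole. Let $s$ be its arc length, and write
\[
\ttt=(r_s,z_s)=(\cos\theta,\sin\theta),\qquad \nn=(-\sin\theta,\cos\theta).
\]
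We have $\theta=\pi/2$ at the equator. At the pole $\theta=\pi$, since the initial curve is embedded. The principal curvatures are $\theta_s$ and $\ka=\sin\theta/r$, so
\[
h=\theta_s+\ka,\qquad |A|^2=(h-\ka)^2+\ka^2.
\]
The equator is a material circle and the flow preserves area. Hence
\[
m=\int_0^sr\,ds\in[0,M]
\]
is a Lagrangian coordinate, and $M$ does not depend on time. We have
\begin{equation}\label{eq:static}
\p_s=r\p_m,\qquad \Delta f=(r^2f_m)_m,\qquad (r^2)_m=2\cos\theta,\qquad (r\sin\theta)_m=h\cos\theta.
\end{equation}
Unless another measure is shown, integrals are over $[0,M]$ with respect to $dm$. The symbols $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ denote the corresponding $L^2$, $L^1$ and $L^\infty$ norms.

Write $\vv=r\nu\,\ttt+V\nn$, $\ga=\dot r/r$ and $\omega=\dot\theta$. Incompressibility means that $\vv_s=-\ga\ttt+\omega\nn$. Thus $S$ has the eigenvalue $-\ga$ along meridians and $\ga$ along parallels, and $D_t(f_s)=(\dot f)_s+\ga f_s$. In components,
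\begin{equation}\label{eq:kin}
\ga=\nu\cos\theta-\ka V,\qquad \omega=V_s+\beta,\qquad \beta:=(rh-\sin\theta)\nu,\qquad (r^2\nu)_m=hV.
\end{equation}
Differentiating $\ka=\sin\theta/r$, $h=r\theta_m+\ka$ and $(r^2)_m=2\cos\theta$ in time, we obtain
\begin{align}
\dot\ka&=V_m\cos\theta+\ka^2V+\nu(h-2\ka)\cos\theta,\label{eq:kdot}\\
\dot h&=(r\omega)_m+\ga(h-2\ka)=LV+r^2\nu h_m,\label{eq:hdot}\\
r\ga_s&=-2\ga\cos\theta-\omega\sin\theta.\label{eq:gs}
\end{align}
By symmetry, $r\nu$, $\omega$ and $\ga\cos\theta$ vanish at $m=0$ and at $m=M$. So does $f_s$, for every smooth invariant function $f$ on the surface. For this reason our integrations by parts produce no boundary terms.

\section{New formulation of the system}

\subsection{The normal velocity and the mean curvature}

We call $N=\sigma-\mu\ga+\frac12h^2$ the tension. The tangential part of $\dv_\Gamma S$ is $-(\ga_s+2\ga\cos\theta/r)\ttt$, which equals $\ka\omega\ttt$ by \eqref{eq:gs}. Its normal part is $\ga(2\ka-h)\nn$. So \eqref{eq:mom} can be written as
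\begin{equation}\label{eq:acc}
\dot\vv=\Big(N_s-hh_s-\frac{2\mu\ga\cos\theta}{r}\Big)\ttt+\big(-Lh+Nh+2\mu\ga\ka\big)\nn,
\end{equation}
and the first bracket equals $\sigma_s+\mu\ka\omega$. On the other hand,
\[
\dot\vv=\big(r\dot\nu+r\ga\nu-V\omega\big)\ttt+\big(\dot V+r\nu\omega\big)\nn.
\]
The normal components, together with \eqref{eq:hdot}, give
\begin{equation}\label{eq:sys}
\left\{
\begin{array}{l}
\dot h=LV+r^2\nu h_m,\\[1mm]
\dot V=-Lh-2\mu\ka^2V-r^2\nu V_m+Nh+\cR,\qquad \cR=2\mu\ka\nu\cos\theta-r\nu\beta.
\end{array}\right.
\end{equation}
The tangential components give
\begin{equation}\label{eq:tan}
\sigma_m=\dot\nu+\ga\nu-(V+\mu\ka)\big(V_m+(h-\ka)\nu\big).
\end{equation}

\subsection{The equation of the tension}

From $\vv_s=-\ga\ttt+\omega\nn$ we get $\ttt\cdot(\dot\vv)_s=-\dot\ga-\omega^2+\ga^2$. Since $\ddot r/r=\dot\ga+\ga^2$, it follows that $\dv_\Gamma\dot\vv=2\ga^2-\omega^2$. We take the divergence of \eqref{eq:acc}, using $\dv_\Gamma(f_1\ttt+f_2\nn)=(rf_1)_m-hf_2$, and find
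\begin{equation}\label{eq:N}
(\Delta-h^2)N=\cG+2\mu(\ga\cos\theta)_m,\qquad \cG=h_s^2-\omega^2+2\ga^2+2\mu\ga\ka h-|A|^2h^2.
\end{equation}
In particular, $\dot V$ and $\dot h$ are determined by the state $(\Gamma,\vv)$.

\subsection{The isothermal coordinate}

Near the neck we use $x=\int_0^mr^{-2}dm\in[0,\infty)$. Invariant functions on the surface extend to smooth even functions of $x$. From now on a prime denotes $\p_x=r\p_s=r^2\p_m$, and $\p_t$ denotes the time derivative at fixed $x$. Then $dm=r^2dx$ and
\begin{equation}\label{eq:ode}
\theta'=rh-\sin\theta,\qquad r'=r\cos\theta,\qquad z'=r\sin\theta,\qquad \Delta f=r^{-2}f''.
\end{equation}
With $\xi=\dot x$ we have
\begin{equation}\label{eq:xi}
\dot f=\p_tf+\xi f',\qquad \xi'=-2\ga,\qquad \xi|_{x=0}=0.
\end{equation}
The catenoid with neck radius $\la$ is given by $r=\la\cosh x$ and $\theta=\theta_0$, where $\sin\theta_0=\sech x$ and $\cos\theta_0=\tanh x$. We put
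\[
k=\sech^2x,\qquad p=1+|\ka|.
\]

\begin{Lemma}\label{lem:cat}
Suppose that $|h|\le5$ on $[0,x_1]$, where $\la e^{x_1}\le\frac1{10}$. On this interval,
\begin{equation}\label{eq:cat}
|\theta-\theta_0|\le10\la e^x,\qquad \Big|\log\frac{r}{\la\cosh x}\Big|\le10\la e^x.
\end{equation}
Consequently $r^2$ and $\la^2+m$ are comparable to $\la^2e^{2x}$, and
\begin{equation}\label{eq:kexp}
\ka=\frac k\la+O(1),\quad \ka\cos\theta=\frac{k\tanh x}\la+O(1),\quad \ka^2=\frac k{r^2}+O(p),\quad |A|^2=\frac{2k}{r^2}+O(p).
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{eq:ode}, $r\le\la e^x$. The difference $\vartheta=\theta-\theta_0$ vanishes at $0$ and satisfies
\[
\vartheta'=rh-2\cos(\theta_0+\vartheta/2)\sin(\vartheta/2).
\]
As long as $|\vartheta|\le1$, the cosine is at least $-\frac12$, so $|\vartheta|'\le5\la e^x+\frac12|\vartheta|$. This gives $|\vartheta|\le10\la(e^x-e^{x/2})<1$. The second bound follows by integrating $\cos\theta-\cos\theta_0$. The remaining statements follow by substituting \eqref{eq:cat} into $m=\int_0^xr^2dx$ and $\ka=\sin\theta/r$.
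\end{proof}

\section{The linearized system}

On the catenoid $r^2L=L_0:=\p_x^2+2k$, and the linearization of \eqref{eq:sys} is
\begin{equation}\label{eq:lin}
r^2\p_th=L_0V,\qquad r^2\p_tV=-L_0h-2\mu kV.
\end{equation}
Integrals with respect to $dx$ are over $(0,\infty)$ unless limits are shown.

\subsection{Stationary solutions}

The kernel of $L_0$ is spanned by $\tanh x$ and $\psi=x\tanh x-1$. The function
\[
\varphi(x)=2\psi(x)\int_x^\infty k(u)\psi(u)\tanh u\,du-\psi'(x)\tanh x
\]
is even and bounded, and it solves $L_0\varphi=-2k\psi$. The functions $\psi'-1$ and $\varphi'$ are $O(e^{-3x/2})$ for $x\ge0$, and so are their derivatives. The even stationary solutions of \eqref{eq:lin} are
\begin{equation}\label{eq:profile}
V_0=b\psi,\qquad h_0=F\psi+\mu b\varphi,\qquad b,F\in\mathbb R.
\end{equation}

\begin{Lemma}\label{lem:volterra}
Let $r$ be comparable to $\la e^x$ on $[0,x_1]$. If $f(0)=f'(0)=0$ and $\int_0^{x_1}r^{-2}|L_0f|^2dx\le a^2$, then
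\[
|f(x)|+|f'(x)|+\|f''\|_{L^2((0,x);dx)}\ls a\la e^x\qquad\text{for }0\le x\le x_1.
\]
\end{Lemma}

\begin{proof}
Variation of constants gives $f(x)=\int_0^xG(x,u)L_0f(u)\,du$, where
\[
G(x,u)=(x-u)\tanh x\tanh u+\tanh x-\tanh u.
\]
Since $|G|+|\p_xG|\ls1+x-u$, the Cauchy-Schwarz inequality bounds $f$ and $f'$. For $f''$ we use $f''=L_0f-2kf$.
\end{proof}

\subsection{The quadratic terms}

The motion of the neck will enter the energy estimate through the expressions
\[
\cB(f,g)=-2(kfg')'-2g(kf')',\qquad \cC(f,g)=4kf\,(g'\tanh x+kg).
\]
We use the norms
\[
\|f\|_k^2=\int kf^2dx,\qquad \|f\|_Y^2=\int e^{-x}\big(f^2+f'^2+f''^2\big)dx.
\]
Since $e^{-x/2}(|f|+|f'|)\ls\|f\|_Y$ and $\sqrt k\le2e^{-x}$, we have
\begin{equation}\label{eq:tri}
\int|f_1|\,\big(|\cB(f_2,f_3)|+|\cC(f_2,f_3)|\big)dx\ls\|f_1\|_k\|f_2\|_Y\|f_3\|_Y.
\end{equation}
For smooth even functions which, with their derivatives, grow at most polynomially, integration by parts gives
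\begin{equation}\label{eq:T}
\cT(f_1,f_2,f_3):=\int f_1\cB(f_2,f_3)\,dx=2\int k\big(f_1f_2'f_3'+f_1'f_2f_3'+f_1'f_2'f_3\big)dx.
\end{equation}
Thus $\cT$ is symmetric, and when \eqref{eq:tri} is applied to $\cT$ the weak norm may be put on any of the three arguments.

The next lemma contains the cancellation on which the proof rests. The functions $a_0$ and $g_0$ in it are the material derivatives of the profiles \eqref{eq:profile}, with $b$ and $F$ frozen, on a catenoid with $\dot\la=b$.

\begin{Lemma}\label{lem:cancel}
Put $\xi_0=-V_0'/\la$, $a_0=\xi_0V_0'$, $g_0=\xi_0h_0'$ and $\Phi=L_0g_0-2\mu ka_0$. For every function $a$ with $\|a\|_k<\infty$,
\begin{equation}\label{eq:cancel}
\begin{split}
&\frac1\la\cT(g_0,V_0,V_0)-\frac1\la\int a\big(\cB(V_0,h_0)+\mu\,\cC(V_0,V_0)\big)dx-2\mu\|a\|_k^2\\
&\qquad=-2\mu\|a-a_0\|_k^2+\int(a-a_0)\Phi\,dx.
\end{split}
\end{equation}
Moreover, $\Phi=\la^{-1}b\,(b\Phi_1+F\Phi_2)$ with fixed functions $\Phi_1,\Phi_2=O(e^{-3x/2})$.
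\end{Lemma}

\begin{proof}
Since $L_0V_0=0$, we have $\xi_0'=2kV_0/\la$. Hence, for every $f$,
\[
(\xi_0L_0f)'-L_0(\xi_0f')=-(\xi_0'f')'+2f(k\xi_0)'=\la^{-1}\cB(V_0,f),
\]
and $2V_0(k\xi_0)'=\la^{-1}\cC(V_0,V_0)$. We take $f=V_0$ and then $f=h_0$, for which $L_0h_0=-2\mu kV_0$. This gives
\[
\la^{-1}\cB(V_0,V_0)=-L_0a_0,\qquad \la^{-1}\big(\cB(V_0,h_0)+\mu\,\cC(V_0,V_0)\big)=-L_0g_0-2\mu ka_0.
\]
The functions $a_0$ and $g_0$ are even and bounded, and their derivatives decay. Therefore $\int g_0L_0a_0\,dx=\int a_0L_0g_0\,dx$, and the left side of \eqref{eq:cancel} equals
\[
\int(a-a_0)L_0g_0\,dx-2\mu\int ka(a-a_0)\,dx.
\]
This is the right side. The form of $\Phi$ follows from the decay of $\psi'-1$, $\varphi'$ and their derivatives.
\end{proof}

\section{Nonlinear system}

\subsection{Bootstrap scheme}

Fix $\delta\in(0,1]$, which will be the initial speed of the two spheres. Constants implied by $\ls$, $\sim$ and $O(\cdot)$ depend only on $\mu$ and $\delta$. The initial neck radius $\la_0$ is taken small in terms of these two numbers. We put
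\[
\La=\log\frac1\la,\qquad \La_0=\log\frac1{\la_0},\qquad Q=\frac{\La_0}{\La^2},\qquad P=\frac{Q^2}\la,\qquad \rho=\sqrt{\frac\la Q},\qquad \ell=\log\frac\rho\la.
\]
Here $Q$ and $P$ are the expected sizes of the velocity and the acceleration near the neck, and $\rho$ plays the role of $\sqrt{T-t}$. For $\la\le\la_0$,
\[
\La^{-2}\le Q\le\La^{-1},\qquad \ell=\tfrac12\La+O(\log\La).
\]
In particular, a positive power of $\la$ is much smaller than any fixed power of $Q$ or $\La^{-1}$.

Define $b_*$ and $F_*$ by requiring that $V=b_*\psi$ and $h=F_*\psi+\mu b_*\varphi$ at $x=0$. Since $\psi(0)=-1$, we have $b_*=\dot\la$. Finally, let
\[
E=\|\dot V\|^2+\|\dot h\|^2,\qquad \cD=\|\ka\dot V\|^2,\qquad \cE=\sqrt E+\la^{-1/3}.
\]

We call a symmetric state \emph{admissible} if, with $\la_0=\la$,
\begin{gather}
1<M<3,\qquad \inf_{0<m<M}\frac{r^2}{m(M-m)}>\frac14,\qquad |V|+|h|<4,\qquad h>\frac12\ \text{ on }[\rho^2/8,M],\label{eq:I1}\\
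|b_*/Q+\delta|+|F_*/Q-2|<\delta/4,\qquad E+\|V_s\|^2+\|h_s\|^2<\la_0^{-1/4}.\label{eq:I2}
\end{gather}
These conditions are open in the $C^\infty$ topology. We construct admissible states in Section \ref{sec:data}.

In Sections \ref{sec:basic}--\ref{sec:energy} we consider a solution with admissible data, on a time interval starting at $0$ on which
\begin{align}
&|V|+|h|\le5,\label{eq:B1}\\
&|b_*/Q+\delta|+|F_*/Q-2|\le\delta/2,\label{eq:B2}\\
&\|V_s\|^2+\|h_s\|^2\le\la^{-1/3},\label{eq:B3}\\
&E\le Q^3/\la.\label{eq:B4}
\end{align}
By \eqref{eq:B2}, $\la$ and $\rho$ decrease, and we may use $\La$ as a time variable:
\begin{equation}\label{eq:clock}
-\dot\la\sim Q,\qquad \dot\La\sim Q/\la,\qquad t\ls\la_0\La_0.
\end{equation}
By \eqref{eq:B4}, $\cE\ls Q/\rho\le\la^{-1/2}$.

\subsection{Nonlinear estimates}\label{sec:basic}

Put $y=\la^2+m$. We write $O_2(a)$ for a function with $\|\cdot\|\ls a$. Let
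\begin{equation}\label{eq:H}
\cH g(m)=r^{-2}\int_{I_m}|g|,
\end{equation}
where $I_m=[0,m]$ if $m\le M/2$, and $I_m=[m,M]$ otherwise.

\begin{Lemma}\label{lem:basic}
The geometric quantities satisfy
\begin{gather}
r^2\sim\min(y,M-m),\qquad p\sim1+\la/y,\qquad |\nu|+|\beta|\ls1,\qquad |\ga|\ls p,\label{eq:geo}\\
p^2\ls y^{-1},\qquad \|p\|\ls1,\qquad \|p\|_\infty+\|y^{-1}\|\ls\la^{-1}.\label{eq:p}
\end{gather}
For $f=V$ and $f=h$,
\begin{gather}
\|LV\|+\|Lh+2\mu\ka^2V\|\ls\cE,\qquad |\Delta f|\ls p^2+O_2(\cE),\label{eq:Lap}\\
|f_m|\ls y^{-1}+O_2(\la^{-1/2}),\qquad |f_s|\ls y^{-1/2}+\la^{-1/2}.\label{eq:grad}
\end{gather}
The time derivatives and the tension satisfy
\begin{gather}
\|\dot\nu\|+\|\dot\beta\|\ls\la^{-1/2},\qquad \|\dot\ka\|+\|p\omega\|+\|(r\omega)_m\|\ls\la^{-1},\qquad \|\dot\ga\|\ls\la^{-1}+\sqrt\cD,\label{eq:dots}\\
\|N\|\ls\la^{-1/3},\qquad |N|\ls p+\la^{-1/2},\qquad |N'|\ls\la^{-1}.\label{eq:Nest}
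\end{gather}
\end{Lemma}

\begin{proof}
{\bf Step 1. Geometry.} Let $m_0$ be a small absolute constant. On $[0,m_0]$ we have $r^2\sim y$ by Lemma \ref{lem:cat}. On $[M-m_0,M]$, \eqref{eq:static} gives $|r\sin\theta|\le5(M-m)$. Starting from the pole, as long as $r^2\ge M-m$ we get $\sin^2\theta\le25m_0\le\frac12$, and hence $\sqrt2\le-(r^2)_m\le2$. By continuity, $r^2\sim M-m$ on this interval. On $[m_0,M-m_0]$ we use \eqref{eq:I1}, \eqref{eq:clock} and
\[
|D_t(r^2)|=2|r^2\nu\cos\theta-rV\sin\theta|\ls1,
\]
which holds because $r^2\nu=\int_0^mhV$. This proves the first claim in \eqref{eq:geo}.

By \eqref{eq:static}, $r\sin\theta=\la+O(m)$ and $r\sin\theta=O(M-m)$, which gives the claim on $p$. By \eqref{eq:kin}, $|\nu|\le\cH(hV)\ls1$, and the bounds for $\beta$ and $\ga$ follow. Now \eqref{eq:p} is immediate.

{\bf Step 2. Space derivatives.} We have $|\cG|\ls h_s^2+V_s^2+p^2$. Lemma \ref{lem:ell}(3), applied to \eqref{eq:N}, gives
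\begin{equation}\label{eq:N2}
\|\cG\|_1+\|N\|\ls1+\|V_s\|^2+\|h_s\|^2\ls\la^{-1/3}.
\end{equation}
Since $|\cR|\ls p$ and $|r^2\nu f_m|\ls|f_s|$, system \eqref{eq:sys} yields \eqref{eq:Lap}. Next, $|f_m|\le\cH(\Delta f)$ and $\cH(p^2)\ls y^{-1}$. So \eqref{eq:grad} follows from Lemma \ref{lem:ell}(1).

{\bf Step 3. Time derivatives.} Differentiating \eqref{eq:kin}, we get
\begin{gather*}
|\dot\nu+2\ga\nu|\le\cH(\dot hV+h\dot V),\qquad |\dot\beta|\ls|\dot\nu|+p+|\dot h|+|\omega|,\\
|\dot\ga|\ls|\dot\nu|+|\omega|+|\dot\ka|+|\ka\dot V|.
\end{gather*}
Also $\|\omega\|\ls\la^{-1/6}$ by \eqref{eq:B3}, and $\|\omega\|_\infty\ls\la^{-1}$ by \eqref{eq:grad}. With \eqref{eq:kdot} and \eqref{eq:hdot}, this proves \eqref{eq:dots}.

{\bf Step 4. The tension.} By \eqref{eq:tan}, $|\sigma_m|\ls p\,(y^{-1}+O_2(\la^{-1/2}))$. Integration from $m$ to $M$ gives $|\sigma-\sigma(M)|\ls p+\la^{-1/2}$. As $\|\sigma\|\ls\la^{-1/3}$, we get $|\sigma(M)|\ls\la^{-1/2}$, and the pointwise bound for $N$ follows. Finally, $N'=2\mu\ga\cos\theta+\int_0^m(\cG+h^2N)$ by \eqref{eq:N}.
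\end{proof}

\subsection{The modulation equations}

\begin{Lemma}\label{lem:neck}
Let $f$ be either $V-b_*\psi$ or $h-F_*\psi-\mu b_*\varphi$. For $0\le x\le\ell+1$,
\begin{gather}
|f(x)|+|f'(x)|+\|f''\|_{L^2((0,x);dx)}\ls\la e^x\cE,\label{eq:inner}\\
\xi=-\la^{-1}b_*\psi'+O(\la^{-1/2}).\label{eq:xiexp}
\end{gather}
\end{Lemma}

\begin{proof}
Call the two functions $V_1$ and $h_1$. Both have zero Cauchy data at $x=0$. By \eqref{eq:kexp} and \eqref{eq:Lap}, the functions $r^{-2}L_0V$ and $r^{-2}(L_0h+2\mu kV)$ are $O_2(\cE)$ on $\{x\le\ell+1\}$. So Lemma \ref{lem:volterra} applies to $V_1$ with $a\ls\cE$. It then applies to $h_1$, because
\[
L_0h_1=(L_0h+2\mu kV)-2\mu kV_1,\qquad \int_0^{\ell+1}r^{-2}k^2V_1^2\,dx\ls\cE^2.
\]
Finally, $\xi'=2kV/\la+O(1)=-b_*\psi''/\la+O(e^{-x}\cE+1)$, which we integrate from $0$.
\end{proof}

The energy $E$ gives no direct control of $\dot b_*$ and $\dot F_*$. We therefore introduce averaged parameters. Fix $\zeta\in C_c^\infty(-1,1)$ with integral $1$, and set
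\[
b=\frac1\ell\int\zeta(x-\ell)V\,dx,\qquad F=\frac1\ell\int\zeta(x-\ell)h\,dx,\qquad \eta=\frac{\rho\cE}Q+\frac1\La\ls1.
\]

\begin{Proposition}\label{prop:mod}
We have $|b-b_*|+|F-F_*|\ls Q/\La$, and
\begin{equation}\label{eq:mod}
\ell\,\dot b=\frac{\dot\la}\la\,b+O(\eta P),\qquad \ell\,\dot F=\frac{\dot\la}\la\,F+O(\eta P).
\end{equation}
In particular, $|\dot b|+|\dot F|\ls P/\La$.
\end{Proposition}

\begin{proof}
For $|x-\ell|\le1$ we have $r\sim\rho$, and Lemma \ref{lem:neck} gives
\[
V=b_*\ell+O(Q),\qquad V'=b_*+O(\eta Q),\qquad \xi=-\dot\la/\la+O(\la^{-1/2}).
\]
Hence $b=b_*+O(Q/\La)$, and $V'=b+O(\eta Q)$ there. By \eqref{eq:xi},
\[
\ell\dot b+\dot\ell b=\int\zeta(x-\ell)\big(\dot V+(\dot\ell-\xi)V'\big)dx.
\]
The term with $\dot V$ is $O(\sqrt E/\rho)=O(\eta P)$. Since $|\dot\ell|\ls Q/\la$, the other term is $(\dot\ell+\dot\la/\la)b+O(\eta P)$. This proves the claims for $b$. The proof for $F$ is the same, because $\varphi$ is bounded and $\varphi'$ decays exponentially.
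\end{proof}

\subsection{The energy estimate}\label{sec:energy}

Let $\chi_0:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\chi=\chi_0(x-\La/4)$ and
\[
\hat V=\chi V,\qquad \hat h=\chi h,\qquad a=\chi\dot V,\qquad g=\chi\dot h.
\]
Lemma \ref{lem:neck} applies on the support of $\chi$, where $\la e^x\ls\la^{3/4}$. We first discard all terms in $\dot E$ that are smaller than $\la^{-2}$ by a power of $\la$.

\begin{Lemma}\label{lem:id}
We have $\frac12\dot E+2\mu\cD=\cI+O\big(\la^{-23/12}+\la^{1/2}\cD\big)$, where
\[
\cI=\frac1\la\cT(g,\hat V,\hat V)-\frac1\la\int a\big(\cB(\hat V,\hat h)+\mu\,\cC(\hat V,\hat V)\big)dx.
\]
\end{Lemma}

\begin{proof}
We apply $D_t$ to \eqref{eq:sys} and pair the result with $(\dot h,\dot V)$. The operator $L$ is symmetric with respect to $dm$, so the terms $\int\dot hL\dot V$ and $-\int\dot VL\dot h$ cancel. With $\dot L=[D_t,L]$, we obtain $\frac12\dot E+2\mu\cD=I_1+I_2+I_3+I_4$, where
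\begin{align*}
I_1&=\int\dot h\,D_t(r^2\nu h_m)-\int\dot V\,D_t(r^2\nu V_m),& I_2&=\int\dot V(N\dot h+\dot\cR),\\
I_3&=\int\dot Nh\dot V,& I_4&=\int\dot h\,\dot LV-\int\dot V\big(\dot Lh+4\mu\ka\dot\ka V\big).
\end{align*}
Below we use Lemma \ref{lem:basic} and $E\le\la^{-1}$ without further mention.

{\bf Step 1. Estimate of $I_1$ and $I_2$.} Since $(r^2\nu)_m=hV$, integration by parts gives
\[
I_1=\frac12\int hV(\dot V^2-\dot h^2)+\int(\dot\nu+2\ga\nu)\big(rh_s\dot h-rV_s\dot V\big).
\]
As $|rh_s|+|rV_s|\ls\la^{-1/2}$, we get $|I_1|\ls\la^{-3/2}$. Next, $\dot\cR=2\mu\ka\dot\nu\cos\theta+O_2(\la^{-1})$ and $|N|\ls|\ka|+\la^{-1/2}$. Hence
\[
|I_2|\ls\la^{-3/2}+\la^{-1/2}\sqrt\cD.
\]

{\bf Step 2. Estimate of $I_3$.} We differentiate \eqref{eq:N}, using $\dot\omega=(\dot V)_s+\ga V_s+\dot\beta$. This gives $(\Delta-h^2)\dot N=G_1+(G_2)_m$, with
\begin{align*}
G_1&=2h\dot hN-2\dot h\Delta h+2\dot V(r\omega)_m+2\ga(h_s^2-\omega V_s)-2\omega\dot\beta+D_t\big(2\ga^2+2\mu\ga\ka h-|A|^2h^2\big),\\
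G_2&=2\mu D_t(\ga\cos\theta)-2\ga N'+2rh_s\dot h-2r\omega\dot V.
\end{align*}
The last term of $G_1$ is $O(p|\dot\ga|+p|\dot\ka|+p^2|\dot h|)$, and $\sqrt\cD\ls\la^{-3/2}$. Therefore
\[
\|G_1\|_1\ls\la^{-3/2},\qquad \|G_2\|\ls\la^{-1}+\sqrt\cD.
\]
Let $\phi$ solve $(\Delta-h^2)\phi=h\dot V$. Then $\|\phi_m\|\ls\la^{-1/2}$ by Lemma \ref{lem:ell}(2). The function $\phi$ itself is smaller. Indeed,
\[
(\Delta-h^2)\big(\phi+\tfrac12h^2\big)=h(\dot V+\Delta h)+h_s^2-\tfrac12h^4,
\]
and by \eqref{eq:sys} the right side is $O(p^2+|V_s|+|N|+h_s^2)$. Its $L^1$ norm is $O(\la^{-1/3})$, so $\|\phi\|\ls\la^{-1/3}$ by Lemma \ref{lem:ell}(3). It follows that
\[
\|\phi\|_\infty^2\ls\|\phi\|\big(\|\phi\|+\|\phi_m\|\big)\ls\la^{-5/6}.
\]
We conclude that
\[
|I_3|=\Big|\int\phi\,G_1-\int\phi_mG_2\Big|\ls\la^{-23/12}+\la^{-1/2}\sqrt\cD.
\]

{\bf Step 3. Reduction of $I_4$.} Put
\[
\Theta=y^{-1}+\sum_{f\in\{V,h\}}\big(|\Delta f|+|f_m|+f_s^2\big)\ls y^{-1}+\la^{-1}+O_2(\la^{-1/2}).
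\]
On $\{x\ge\La/4\}$ we have $y\gtrsim\la^{3/2}$ and $p\ls\la^{-1/2}$. Together with $\|p\|\ls1$, this gives
\begin{equation}\label{eq:Theta}
\|\Theta\|\ls\la^{-1},\qquad \big\|\mathbf 1_{\{x\ge\La/4\}}\,p\,\Theta\big\|\ls\la^{-5/4}.
\end{equation}
For $f=V$ and $f=h$ we have
\[
\dot Lf=2\ga\Delta f+2\ga'f_m+2f\big((h-\ka)\dot h+(2\ka-h)\dot\ka\big).
\]
By \eqref{eq:kin}--\eqref{eq:gs}, $|\dot h|+|\dot\ka|\ls\Theta$ and
\begin{align*}
\ga&=-\ka V+O(1),& \ga'&=2\ka V\cos\theta-\ka V'+O(1),\\
\ka\dot h&=\ka\Delta V+2\ka^3V+O(\Theta),& \ka\dot\ka&=\ka V_m\cos\theta+\ka^3V+O(\Theta).
\end{align*}
The terms with $\ka^3$ cancel in $\dot Lf$, and we find
\begin{align*}
\dot Lf&=\frac\ka{r^2}\Big(-2Vf''-2fV''-2V'f'+4(Vf)'\cos\theta\Big)+O(\Theta),\\
4\ka\dot\ka V&=\frac{4\ka\cos\theta}{r^2}VV'+4\ka^3V^2+O(\Theta).
\end{align*}
On $\{x\le\La/4\}$, \eqref{eq:kexp} shows that these expressions equal $\la^{-1}r^{-2}\cB(V,f)$ and $\la^{-1}r^{-2}\cC(V,V)$, up to $O(\Theta)$. On $\{x\ge\La/4\}$ they are $O(p\Theta)$, and so are $\la^{-1}r^{-2}\cB(\hat V,\hat f)$ and $\la^{-1}r^{-2}\cC(\hat V,\hat V)$. By \eqref{eq:Theta},
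\[
\dot Lf=\frac{\chi}{\la r^2}\cB(\hat V,\hat f)+O_2(\la^{-5/4}),\qquad 4\ka\dot\ka V=\frac\chi{\la r^2}\cC(\hat V,\hat V)+O_2(\la^{-5/4}).
\]
Since $dm=r^2dx$, we obtain $I_4=\cI+O(\la^{-7/4})$. The inequality $\la^{-1/2}\sqrt\cD\le\la^{-3/2}+\la^{1/2}\cD$ completes the proof.
\end{proof}

The natural size of the terms of $\cI$ is $P^2$, and a bound $\dot E\ls P^2$ would only reproduce \eqref{eq:B4} with a worse constant. We now gain a logarithm.

\begin{Proposition}\label{prop:energy}
We have $E\ls Q^3/(\la\La)$.
\end{Proposition}

\begin{proof}
Let $V_0$, $h_0$, $a_0$, $g_0$ and $\Phi$ be as in Section 4, with the averaged parameters $b(t)$ and $F(t)$. Put
\[
\tilde V=\hat V-V_0,\qquad \tilde h=\hat h-h_0,\qquad \tilde a=a-a_0.
\]

{\bf Step 1. The remainders.} On the support of $\chi$, the right side of \eqref{eq:inner} is $O(\la^{1/4})$. Also $\|(1-\chi)\psi\|_Y+\|(1-\chi)\varphi\|_Y\ls\La\la^{1/8}$. With Proposition \ref{prop:mod}, we get
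\begin{equation}\label{eq:rem}
\|\tilde V\|_Y+\|\tilde h\|_Y\ls Q/\La,\qquad \|V_0\|_Y+\|h_0\|_Y\ls Q,\qquad \|a_0\|_k+\|g_0\|_k\ls P.
\end{equation}
By \eqref{eq:xi},
\[
a=\p_t\tilde V+\dot b\psi-V\p_t\chi+\chi\xi V'.
\]
We have $\|\dot b\psi\|_k\ls P/\La$ and $\|V\p_t\chi\|_k+\|(1-\chi)a_0\|_k\ls\la^{-3/4}$. On the support of $\chi$, Lemma \ref{lem:neck} gives $\xi V'=a_0+O(P/\La)$. The same argument applies to $g$, and we conclude that
\begin{equation}\label{eq:dt}
\|\tilde a-\p_t\tilde V\|_k+\|g-g_0-\p_t\tilde h\|_k\ls P/\La,\qquad \|\p_t\hat V\|_k\ls\|\tilde a\|_k+P/\La.
\end{equation}

{\bf Step 2. The corrections.} Define
\[
\cJ_1=\frac1\la\cT(\tilde h,\hat V,\hat V),\qquad \cJ_2=\int\tilde V\Phi\,dx,\qquad Z=\frac P\La\big(P+\|\tilde a\|_k\big).
\]
The form of $\Phi$ and Proposition \ref{prop:mod} give $|\Phi|\ls Pe^{-3x/2}$ and $|\p_t\Phi|\ls\la^{-1}QPe^{-3x/2}$. By \eqref{eq:tri} and \eqref{eq:rem},
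\begin{equation}\label{eq:J}
|\cJ_1|+|\cJ_2|\ls\frac{Q^3}{\la\La}.
\end{equation}
The symmetry of $\cT$ gives
\[
\dot\cJ_1=\frac1\la\cT(\p_t\tilde h,\hat V,\hat V)+\frac2\la\cT(\p_t\hat V,\tilde h,\hat V)-\frac{\dot\la}\la\cJ_1,
\]
and the last two terms are $O(Z)$. Hence \eqref{eq:tri}, \eqref{eq:rem} and \eqref{eq:dt} imply
\[
\cI=\dot\cJ_1+\frac1\la\cT(g_0,V_0,V_0)-\frac1\la\int a\big(\cB(V_0,h_0)+\mu\,\cC(V_0,V_0)\big)dx+O(Z).
\]
Similarly, $\int\tilde a\,\Phi\,dx=\dot\cJ_2+O(P^2/\La)$. Lemma \ref{lem:cancel} now yields
\begin{equation}\label{eq:key}
\cI-2\mu\|a\|_k^2=\dot\cJ_1+\dot\cJ_2-2\mu\|\tilde a\|_k^2+O(Z).
\end{equation}

{\bf Step 3. Conclusion.} On the support of $\chi$ we have $\sin^2\theta=k\,(1+O(\la^{1/2}))$ by \eqref{eq:cat}. Thus
\[
\cD=\int\sin^2\theta\,\dot V^2dx\ge(1-C\la^{1/2})\|a\|_k^2.
\]
We combine this with Lemma \ref{lem:id} and \eqref{eq:key}, and use $\la^{1/2}\|a\|_k^2\ls\la^{1/2}(\|\tilde a\|_k^2+P^2)$ and $\la^{-23/12}\ls P^2/\La$. By Young's inequality,
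\[
\frac d{dt}\Big(\frac12E-\cJ_1-\cJ_2\Big)+\mu\|\tilde a\|_k^2\ls\frac{P^2}\La.
\]
By \eqref{eq:clock},
\[
\int_0^t\frac{P^2}\La\,dt\ls\La_0^3\int_{\La_0}^\La u^{-7}e^u\,du\ls\frac{Q^3}{\la\La}.
\]
The last quantity increases with time and dominates $E(0)$, by \eqref{eq:I2}. The claim follows from \eqref{eq:J}.
\end{proof}

\subsection{Proof of the main result}

\begin{Theorem}\label{thm:adm}
Let $\mu>0$ and $\delta\in(0,1]$. Every admissible state with sufficiently small $\la_0$ generates a solution with a finite maximal time $T$ and with properties (1)--(3) of Theorem \ref{thm:main}.
\end{Theorem}

\begin{proof}
The inequalities \eqref{eq:B1}--\eqref{eq:B4} are strict at $t=0$. In Steps 1--3 we show that they remain strict as long as they hold. By continuity, they then hold on all of $[0,T)$.

{\bf Step 1. The energy and the parameters.} Proposition \ref{prop:energy} improves \eqref{eq:B4} and gives $\eta\ls\La^{-1/2}$. By \eqref{eq:mod} and \eqref{eq:clock}, $db/d\La=-b/\ell+O(Q\La^{-3/2})$, and likewise for $F$. Since $1/\ell=2/\La+O(\La^{-2}\log\La)$ and $dQ/d\La=-2Q/\La$, we obtain
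\begin{equation}\label{eq:conv}
\Big|\frac d{d\La}\frac bQ\Big|+\Big|\frac d{d\La}\frac FQ\Big|\ls\La^{-3/2}.
\end{equation}
So $b/Q$ and $F/Q$ stay within $O(\La_0^{-1/2})$ of their initial values. By Proposition \ref{prop:mod}, so do $b_*/Q$ and $F_*/Q$. This improves \eqref{eq:B2}.

{\bf Step 2. The first derivatives.} Let $f=V$ or $f=h$. Fix $t$, write $\la=\la(t)$, and let $t_1\in[0,t]$ be the first time at which $\la(t_1)\le\la^{1/2}$. By \eqref{eq:B4} and \eqref{eq:clock},
\[
\|f(t)-f(t_1)\|\le\int_{t_1}^t\sqrt E\,dt\ls\la(t_1)^{1/2}\le\la^{1/4}.
\]
We have $\|f_s(t_1)\|^2\le\la^{-1/4}$, by \eqref{eq:B3} if $t_1>0$ and by \eqref{eq:I2} if $t_1=0$. Also $r(m,t)\ls r(m,t_1)$ by \eqref{eq:geo}. Using \eqref{eq:B1} and \eqref{eq:Lap}, we get
\begin{align*}
\|f_s(t)\|^2&=\int r(t)^2f_m(t)f_m(t_1)-\int\big(f(t)-f(t_1)\big)\Delta f(t)\\
&\ls\|f_s(t)\|\,\|f_s(t_1)\|+\|p\|^2+\la^{1/4}\cE.
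\end{align*}
Thus $\|f_s(t)\|^2\ls\la^{-1/4}$, which improves \eqref{eq:B3}.

{\bf Step 3. Pointwise bounds.} By \eqref{eq:cat}, the label $m=\rho^2/8$ corresponds to a point with $|x-\ell|\le1$. For $m\le\rho^2/8$, \eqref{eq:inner} gives
\begin{equation}\label{eq:in}
V=b_*x+O(Q),\qquad h=F_*x+O(Q).
\end{equation}
By \eqref{eq:B2} and $Q\La\le1$, we have $|V|+|h|\le2$ there.

We turn to the other labels, with $f=V$ or $f=h$. On $\{x\le\ell\}$ we have $|f'|\ls Q$ by \eqref{eq:inner}. On $\{x\ge\ell\}$ we have $p\ls1$, so $\Delta f=O_2(Q/\rho)$ there. We integrate $(f')_m=\Delta f$ from $x=\ell$ or from the pole, and find $|f_m|\ls Q/m+\cH(\mathbf 1_{\{x\ge\ell\}}\Delta f)$. Hence
\[
\|f_m\|_{L^2(\rho^2/8,M)}\ls Q/\rho.
\]
Let $t_1<t_2$ with $\La(t_2)\le\La(t_1)+1$. Proposition \ref{prop:energy} gives $\|f(t_2)-f(t_1)\|\ls\La^{-1/2}Q\rho$, with the right side evaluated at $t_1$. The one-dimensional interpolation inequality on $[\rho(t_1)^2/8,M]$ then shows that, on this interval,
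\[
|f(t_2)-f(t_1)|\ls(\La^{-1/4}Q)(t_1).
\]
Let $t_m\ge0$ be the first time at which $\rho^2/8\le m$. Summing over unit steps in $\La$, we obtain
\begin{equation}\label{eq:frozen}
|f(m,t_2)-f(m,t_1)|\ls(\La^{3/4}Q)(t_1)\le\La_0^{-1/4}\qquad\text{for }t_m\le t_1\le t_2.
\end{equation}
At time $t_m$ we have $|V|+|h|<4$ at the label $m$, by \eqref{eq:in} if $t_m>0$ and by \eqref{eq:I1} if $t_m=0$. So \eqref{eq:frozen} improves \eqref{eq:B1}.

{\bf Step 4. The neck closes.} By \eqref{eq:clock}, $T\ls\la_0\La_0$ is finite. If $\la$ had a positive limit at $T$, then Lemma \ref{lem:basic} would bound $|A|+|\vv|+|S|+|\sigma|$, contrary to Proposition \ref{prop:cont}. Hence $\la\to0$. By \eqref{eq:conv} and \eqref{eq:B2}, $b_*/Q$ has a negative limit, so $\La^2\dot\la\to-c$ for some $c>0$. Integration gives $\la\La^2=(c+o(1))(T-t)$. In particular $\La/|\log(T-t)|\to1$, and the rate in (1) follows.

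{\bf Step 5. Embeddedness.} We claim that $h>0$ for $x\ge x_0$, including the pole, where $x_0$ depends only on $\mu$ and $\delta$. For $m\le\rho^2/8$ this follows from \eqref{eq:in} and $F_*\ge\frac32Q$. For the other labels, either $t_m=0$ and $h(m,0)>\frac12$, or $t_m>0$ and $h(m,t_m)\ge\frac12(Q\La)(t_m)$ by \eqref{eq:in}. In both cases \eqref{eq:frozen} gives
\begin{equation}\label{eq:pos}
h(m,t)\ge\tfrac12h(m,t_m)>0\qquad\text{for }t_m\le t<T.
\end{equation}

On $[0,x_0]$ we have $0<\theta<\pi$ by \eqref{eq:cat}. Beyond $x_0$, $\theta'=rh>0$ wherever $\sin\theta=0$. So $\theta$ cannot reach $0$. If it reached $\pi$ at a finite $x$, it would exceed $\pi$ from there on. This is impossible, since at the pole $\theta=\pi$ and $\theta_s=h/2>0$. Therefore $z_s=\sin\theta>0$ away from the pole, and $\Gamma_t$ is embedded.

{\bf Step 6. The limits.} The bounds in (2) follow from \eqref{eq:B1}, \eqref{eq:geo} and $\ka|_{m=0}=1/\la$. By \eqref{eq:ode} and \eqref{eq:cat}, $\la^{-1}(r,z)\to(\cosh x,x)$ in $C^2$ on bounded $x$-intervals. As $z$ is increasing, no other part of $\la^{-1}\Gamma_t$ enters a bounded region. This proves (2).

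Since $\vv$ is bounded, $\RR(\cdot,t)$ converges uniformly, and the equator tends to the origin. For $m>0$, $h$ converges by \eqref{eq:frozen}. So does $\theta$, because $|\dot\theta|\ls m^{-1/2}+\la^{-1/2}$ is integrable in time. By \eqref{eq:geo}, the limit curve satisfies
\[
r^2\sim\min(m,M-m),\qquad |\sin\theta|\ls r,\qquad |\theta_s|\ls1.
\]
It is thus a $C^{1,1}$ curve of finite length that meets the axis only at its ends, and at right angles. Its height is nondecreasing. The height cannot be constant on an interval, for then $h=0$ there, contrary to \eqref{eq:pos}. So the curve generates an embedded $C^{1,1}$ sphere that lies in $\{z>0\}$ except for the origin. This sphere and its mirror image form the limit, which proves (3).
\end{proof}

\subsection{Construction of the initial data}\label{sec:data}

In this subsection $o(1)$ refers to $\la_0\to0$ with $\delta$ fixed.

{\bf The surface.} Let $V_0$ and $h_0$ be the profiles \eqref{eq:profile} with $b=-\delta/\La_0$ and $F=2/\La_0$. We solve \eqref{eq:ode} with $h=h_0$ and $(\theta,r,z)|_{x=0}=(\pi/2,\la_0,0)$, for $\la_0e^{|x|}\le8/\La_0$. Since $h_0$ is even, this gives a smooth neck that is symmetric in $z$. On it $|h_0|\le2+o(1)$, so $r=(1+o(1))\la_0\cosh x$ by Lemma \ref{lem:cat}.

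On the annulus $\mathcal A=\{1\le\La_0r\le2\}$ we have $x=(1+o(1))\La_0$. Therefore $\theta=o(1)$, $h_0=2+o(1)$ and $V_0=-\delta+o(1)$ on $\mathcal A$. By \eqref{eq:static},
\[
r^2\ka=\la_0+\int_{\la_0}^rh\,r\,dr,\qquad r\p_r\ka=h-2\ka.
\]
It follows that $(r\p_r)^j(\ka-1)=o(1)$ on $\mathcal A$ for $0\le j\le3$. With $\chi_1=\chi_0(\La_0r-1)$, we replace $\ka$ on $\mathcal A$ by $\chi_1\ka+1-\chi_1$, and recover the curve from $\sin\theta=r\ka$. The new curve continues smoothly, for $r\ge2/\La_0$, as the profile of a unit sphere centered on the axis. We close the surface with that sphere and its mirror image.

Then $M=2+o(1)$, $|h|\le2+o(1)$ everywhere, and $h=2+o(1)$ beyond the part $r\le1/\La_0$ of the neck. For $x\ge\ell-1$ we have $h\ge1-o(1)$. Since $h>0$ for $x\ge x_0$, the surface is embedded by the argument of Step 5. On the neck and on $\mathcal A$, Lemma \ref{lem:cat} gives $m\le(1+o(1))r^2$. On the spherical part the ratio $r^2/(m(M-m))=(m+2-M)/m$ is monotone, and it equals $2/M$ at the pole. So this ratio is at least $\frac12-o(1)$ everywhere.

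{\bf The velocity.} We extend $\chi_1$ by $0$ to the spherical part, and set
\[
V=\chi_1V_0-(1-\chi_1)\,\delta\cos\theta+c_1\zeta_1.
\]
Here $\zeta_1\ge0$ is a fixed nonzero bump function supported near the pole, and $c_1$ is chosen so that $\int hV=0$. Since $\cos\theta$ has mean zero on a sphere, $c_1=o(1)$. Let $\nu=r^{-2}\int_0^mhV$. The field $r\nu\ttt$ is the gradient of a solution of $\Delta U=hV$, so it is smooth. Thus $\vv=r\nu\ttt+V\nn$ is smooth and incompressible. We have $|V|\le\delta+o(1)$, and \eqref{eq:I1} holds.

{\bf Verification of \eqref{eq:I2}.} By construction $b_*=-\delta Q$, $F_*=2Q$, and
\[
\|V_s\|^2+\|h_s\|^2=\int(V'^2+h'^2)\,dx\ls1.
\]
The proofs of \eqref{eq:geo}, \eqref{eq:p} and the first inequality in \eqref{eq:N2} need only \eqref{eq:I1} at $t=0$. Hence $\|p\|+\|N\|\ls1$. On the part $r\le1/\La_0$ of the neck, $L_0V=L_0h+2\mu kV=0$, so $LV$ and $Lh+2\mu\ka^2V$ are $O(p)$ by \eqref{eq:kexp}. They are $O(\La_0^2)$ on $\mathcal A$ and $O(1)$ on the spherical part. By \eqref{eq:sys}, $E\ls\La_0^2$, and the state is admissible.

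Finally, $|\vv|\le C\delta$ with an absolute constant $C$, and $\int_\Gamma H^2dA=\pi\int h^2=8\pi+o(1)$. Given $\alpha$, we choose first $\delta$ and then $\la_0$ small. A neighborhood of the resulting state consists of admissible states that satisfy the two inequalities of Theorem \ref{thm:main}. In view of Theorem \ref{thm:adm}, this proves Theorem \ref{thm:main}.\hfill$\square$

\section{Appendix}

\subsection{Proof of the continuation criterion}

We prove Proposition \ref{prop:cont}. Let $W=r\nu\ttt$ and $q=\sigma+\frac12h^2$. In this subsection $\nabla$, $\dv$ and the Sobolev norms are those of the induced metric. In invariant form, \eqref{eq:sys} and \eqref{eq:N} read
\begin{align*}
\dot h&=\Delta V+W\cdot\nabla h+|A|^2V,\\
\dot V&=-\Delta h-W\cdot\nabla V-|A|^2h+qh+\mu\langle S,A\rangle-A(W,W),\\
(\Delta-h^2)q&=-\mu\dv\dv S+|\nabla h|^2-|\nabla V+AW|^2+|S|^2+\mu h\langle S,A\rangle-|A|^2h^2.
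\end{align*}
Suppose that $|A|+|\vv|+|S|+|\sigma|$ is bounded on a finite interval $[0,T_1)$. Then $q$ and $\nabla W=S+VA$ are bounded, and the metrics, whose time derivative is $2S$, are uniformly equivalent. Constants may now depend on these bounds and on $j$. The interpolation inequalities for tensors \cite[Section 12]{Hamilton} give
\begin{equation}\label{eq:moser}
\big\||\nabla^{i_1}U_1|\cdots|\nabla^{i_n}U_n|\big\|_{L^2}\ls\sum_{l=1}^n\|U_l\|_{H^j},\qquad i_1+\dots+i_n\le j,
\end{equation}
for bounded tensors $U_1,\dots,U_n$.

Let $Y_j^2=1+\|V\|_{H^j}^2+\|h\|_{H^j}^2$. By the Codazzi equation, $\nabla A$ is totally symmetric and $\dv A=\nabla h$. Likewise, $\nabla W$ is symmetric and $\dv W=hV$. We integrate by parts, commute derivatives, and bound the curvature terms by \eqref{eq:moser}. Induction on $j$ gives
\[
\|A\|_{H^j}+\|W\|_{H^{j+1}}+\|S\|_{H^j}\ls Y_j.
\]
The equation for $q$ then gives $\|q\|_{H^j}\ls Y_j$ for $j\ge2$ in the same way.

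Now we apply $\nabla^i$, $i\le j$, to the equations for $h$ and $V$. The commutators of $\nabla^i$ with $D_t$, $\Delta$ and $W\cdot\nabla$ produce products of the bounded tensors $S,A,W,\nabla W,V,h$ with at most $j$ derivatives in total. By \eqref{eq:moser} they are $O(Y_j)$ in $L^2$, and so are the derivatives of the zeroth-order terms. When we pair with $(\nabla^ih,\nabla^iV)$, the Laplacians cancel, and the transport terms are controlled by $\|\dv W\|_{L^\infty}$. Thus $\frac d{dt}Y_j^2\ls Y_j^2$, and $Y_j$ is bounded on $[0,T_1)$. For a solution that is only known to be in $H^j$, the computation is justified as usual by regularizing with $(1-\epsilon\Delta)^{-1}$.

Let $[0,T)$ be the maximal interval of the solution of \cite{WZZ} with $j=5$. The assumed bound holds on its compact subintervals. Let $j>5$ be odd. By local existence and uniqueness, the solution has the $H^j$ regularity for a short time. If this regularity holds on $[0,T_1)$ with $T_1<T$, then it holds at $T_1$ by the estimate above, and hence beyond $T_1$. So the solution is smooth on $[0,T)$. If $T<\infty$ and the assumed bound holds on $[0,T)$, then all covariant derivatives of $A$, $\vv$ and $S$ are bounded. The solution then converges smoothly as $t\to T$ (cf.\ \cite[Section 14]{Hamilton}) and can be continued, a contradiction.\hfill$\square$

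\subsection{Elliptic estimates}

\begin{Lemma}\label{lem:ell}
Assume that $1<M<3$, $r^2\gtrsim\min(m,M-m)$ and $|h|\le5$.
\begin{enumerate}
\item[(1)] The operator \eqref{eq:H} satisfies $\|\cH f\|+\|r\cH f\|_\infty\ls\|f\|$ and $\|\cH f\|_\infty\ls\|f\|_\infty$.
\item[(2)] For $f\in L^2$, the equation $(\Delta-h^2)\phi=f$ has a unique invariant solution on the closed surface, and $\|\phi\|_\infty+\|\phi_m\|\ls\|f\|$.
\item[(3)] Let $U$ be a smooth invariant function with $(\Delta-h^2)U=f_1+(f_2)_m$, where $f_2(0)=f_2(M)=0$. Then $\|U\|\ls\|f_1\|_1+\|f_2\|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) follows from the inequalities of Hardy and Cauchy-Schwarz.

For (2), let $\bar\phi$ be the mean of $\phi$. The Poincar\'e inequality on a round sphere gives
\[
\|\phi-\bar\phi\|^2\le\frac12\int m(M-m)\phi_m^2\ls\int r^2\phi_m^2.
\]
By Willmore's inequality $\int h^2\ge4$, so $4\bar\phi^2\le2\int h^2\phi^2+50\|\phi-\bar\phi\|^2$. Hence
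\[
\|\phi\|^2\ls\int\big(r^2\phi_m^2+h^2\phi^2\big).
\]
This gives unique solvability and $\|\phi\|+\|\Delta\phi\|\ls\|f\|$. As $|\phi_m|\le\cH(\Delta\phi)$, part (1) bounds $\|\phi_m\|$, and the Sobolev inequality on $[0,M]$ bounds $\|\phi\|_\infty$.

For (3), we apply (2) with $f=U$ and obtain
\[
\|U\|^2=\int\phi f_1-\int\phi_mf_2\ls\|U\|\big(\|f_1\|_1+\|f_2\|\big).\qedhere
\]
\end{proof}

\end{document}
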